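# The distribution of sums of free and independent operators, and the noncommutative Khintchine inequality at $p=0$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the noncommutative Khintchine inequality at $p=0$, as a pointwise inequality between distribution functions. From it we determine, up to absolute constants, the singular value distribution of an arbitrary sum of operators that are free with amalgamation. No moment, symmetry or positivity assumption is needed. For conditionally independent operators we obtain Rosenthal's inequality for $0<p<1$, a three series theorem, and $\Phi$-moment inequalities for every doubling function. We also prove the Nikishin–Maurey factorization theorem for noncommutative $L_0$. The method is a nonlinear form of operator scaling.

## 1. Introduction

### Previous results

Johnson and Schechtman [JS] expressed the norm of a sum of independent random variables through the individual summands. Sukochev and Zanin [SZ] proved the free analogue. Jiao, Sukochev, Xie and Zanin [JSXZ] obtained $\Phi$-moment versions for convex doubling $\Phi$, and a quasi-Banach estimate for positive free variables. These results concern independence over the scalars.

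Independence over a subalgebra includes random matrices and series with operator coefficients. The best results known to me in that setting are the following.

* **Khintchine inequalities.** They hold in $L_p$ for $1<p<\infty$ [LP], for $p=1$ [LPP], and for $0<p<1$ by the theorem of Pisier and Ricard [PR]. See [DR, C] for interpolation spaces. The paper [PR] also proves a factorization theorem for operators from a Hilbert space to $L_p$, $p>0$.
* **Free sums.** The operator norm was estimated in [V1, J] and the $L_p$-norms, $p\ge1$, in [JPX]. Cadilhac and Ricard [CR] treated all fully symmetric Banach spaces. This amounts to estimating the averages $\int_0^t\mu(s)\,ds$ of the singular values.
* **Independent sums.** Rosenthal's inequality for $1<p<\infty$ is due to Junge and Xu [JX]. The optimal growth of its constant was found in [JOWZ].

All of these estimate integrals of the singular values. We estimate the singular values themselves. The difficulty is the lower bound, where neither duality nor convexity is available.

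### Notation

Let $(\mathcal M,\tau)$ be a semifinite von Neumann algebra and $L_0(\mathcal M)$ its algebra of $\tau$-measurable operators. Put
$$d(\lambda;x)=\tau\big(\chi_{(\lambda,\infty)}(|x|)\big),\qquad \operatorname{rk}x=d(0;x),\qquad \mu(t;x)=\inf\{\lambda>0:d(\lambda;x)\le t\}.$$
The $\varepsilon_k$ are independent random signs, and sums involving them are measured with the trace $\mathbb E\otimes\tau$. Sequences are finite unless stated otherwise. The letter $C$ denotes absolute constants.

### Results

For $a_k\in L_0(\mathcal M)$, let $K_a(\lambda)$ be the infimum of $\tau(1-e)$ over projections $e\in\mathcal M$ such that
$$\sum_k|ea_ke|^2\le\lambda^2\quad\text{and}\quad\sum_k|ea_k^*e|^2\le\lambda^2 .$$

**Theorem A (Khintchine inequality at $p=0$).** *For every $\lambda>0$,*
$$K_a(3\lambda)\le 192\;d\Big(\lambda;\sum_k\varepsilon_ka_k\Big).$$

For matrices, suppose that $\sum\varepsilon_ka_k$ has on average at most $t$ singular values above $\lambda$. Then, after compression to a deterministic subspace of codimension at most $192t$, both square functions have operator norm at most $3\lambda$. This is a metric version of the comparison between commutative and noncommutative rank [FR].

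Now let $\mathcal B\subset\mathcal M_k\subset\mathcal M$ be unital von Neumann subalgebras, with $\tau$ semifinite on $\mathcal B$. Let $\mathcal E:\mathcal M\to\mathcal B$ be the trace-preserving conditional expectation.

The $\mathcal M_k$ are *pairwise independent* if $\mathcal E(ab)=\mathcal E(a)\mathcal E(b)$ for $a\in\mathcal M_k$, $b\in\mathcal M_j$, $j\ne k$. They are *independent* if this holds for $a\in\mathcal M_k$ and all $b$ in the von Neumann algebra generated by $\mathcal M_1,\dots,\mathcal M_{k-1}$. Algebras that are free over $\mathcal B$ are independent. Classically independent random matrices give another example, with $\mathcal B$ the constant matrices.

For $y_k\in\mathcal M_k$ put
$$\|y\|_\cap=\max\Big\{\max_k\|y_k\|,\ \Big\|\sum_k\mathcal E(y_k^*y_k)\Big\|^{1/2},\ \Big\|\sum_k\mathcal E(y_ky_k^*)\Big\|^{1/2}\Big\}.$$
Fix $x_k\in L_0(\mathcal M_k)$. A *truncation* of $x$ is a pair $(e,y)$, where $e\in\mathcal B$ is a projection and $y_k\in\mathcal M_k$. Its *cost* is
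$$\tau(1-e)+\sum_k\operatorname{rk}\big(e(x_k-y_k)e\big).$$
We define three functions of $\lambda>0$ as the infimum of the cost under a constraint:

* $N_x(\lambda)$: the constraint is $\|y\|_\cap\le\lambda$.
* $N^+_x(\lambda)$: the constraint is $0\le y_k\le\lambda$ and $\sum\mathcal Ey_k\le\lambda$.
* $\widetilde N_x(\lambda)$: the constraint is $\|(y_k-\mathcal Ey_k)\|_\cap\le\lambda$ and $\|\sum\mathcal Ey_k\|\le\lambda$.

These functions do not depend on the relative position of the algebras $\mathcal M_k$.

**Theorem B (independent sums).** *Let $X=\sum\varepsilon_kx_k$ and $\lambda>0$. If the $\mathcal M_k$ are pairwise independent, then*
$$N_x(18\lambda)\le C\,d(\lambda;X).\tag{B1}$$
*If they are independent, then for every $1\le p<\infty$,*
$$d(\lambda;X)\le C_p\sum_{j\ge0}2^{-jp}N_x(2^{-j}\lambda).\tag{B2}$$
*If all $x_k\ge0$, both statements also hold with $\sum x_k$ in place of $X$ and $N_x^+$ in place of $N_x$.*

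Call $x_k$ *symmetric* if some trace-preserving automorphism of $\mathcal M_k$ fixes $\mathcal B$ pointwise and maps $x_k$ to $-x_k$.

**Theorem C (free sums).** *Let $\tau(1)=1$ and let the $\mathcal M_k$ be free over $\mathcal B$. For arbitrary $x_k\in L_0(\mathcal M_k)$, the sum $S=\sum x_k$ satisfies*
$$C^{-1}\widetilde N_x(600\lambda)\le d(\lambda;S)\le2\widetilde N_x(\lambda/4),\qquad\lambda>0 .$$
*One may replace $\widetilde N_x$ by $N_x$ if the $x_k$ are symmetric, and by $N^+_x$ if they are positive.*

Let $D_x(t)=\inf\{\lambda:N_x(\lambda)\le t\}$, and define $D_x^+$ and $\widetilde D_x$ likewise. Theorem C says that $\mu(S)$ and $\widetilde D_x$ agree up to absolute constants and dilations. Hence $\|S\|_E\approx_E\|\widetilde D_x\|_E$ in *every* quasi-Banach symmetric space $E$.

If $\mathcal B=\mathbb C$ and $\tau(1)=1$, then $e\in\{0,1\}$. So $D_x(t)=0$ for $t\ge1$, and spectral truncation gives
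$$D_x(t)\approx\mu\big(t;\textstyle\bigoplus x_k\big)+\big\|\mu(\bigoplus x_k)\chi_{(1,\infty)}\big\|_2,\qquad 0<t<1 .$$
The same holds for $D_x^+$ with the $L_1$-norm. These are the Johnson–Schechtman expressions of [JS, SZ, JSXZ].

**Corollary 1 ($\Phi$-moments).** *Let $\Phi$ be continuous and nondecreasing on $[0,\infty)$, with $\Phi(0)=0$ and $\Phi(2t)\le\kappa\Phi(t)$. Convexity is not assumed. For independent $\mathcal M_k$,*
$$\mathbb E\,\tau\,\Phi\Big(\Big|\sum\varepsilon_kx_k\Big|\Big)\approx_\kappa\int_0^\infty\Phi(D_x(t))\,dt .$$
*The corresponding equivalence for $\tau\Phi(|\sum x_k|)$ holds with $D_x^+$ for positive independent summands, and with $\widetilde D_x$ in the setting of Theorem C.*

Among Orlicz functions, the doubling condition is necessary already for $\mathcal B=\mathbb C$ [JSXZ, Theorem 1.7].

**Corollary 2 (Rosenthal's inequality for $0<p\le1$).** *Let the $\mathcal M_k$ be pairwise independent and let $x_k\in\mathcal M_k$ have finite rank. Put*
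$$R_p(x)=\inf\Big\{\sum\|z_k\|_p^p+\Big\|\Big(\sum\mathcal E(c_k^*c_k)\Big)^{1/2}\Big\|_p^p+\Big\|\Big(\sum\mathcal E(r_kr_k^*)\Big)^{1/2}\Big\|_p^p\Big\},$$
*where $x_k=z_k+c_k+r_k$ with finite rank terms in $\mathcal M_k$. Then, with $C$ independent of $p\in(0,1]$,*
$$\mathbb E\Big\|\sum\varepsilon_kx_k\Big\|_p^p\le R_p(x)\le C\,\mathbb E\Big\|\sum\varepsilon_kx_k\Big\|_p^p .$$

For $\mathcal B=\mathcal M$ the term $z$ can be absorbed into $c$. This gives the Pisier–Ricard theorem with constant $C^{1/p}$. That form of growth is optimal, as the sum $\varepsilon_1+\varepsilon_2$ shows.

**Corollary 3 (three series theorem).** *Let $\tau(1)=1$ and let $(\mathcal M_k)_{k\ge1}$ be an infinite pairwise independent sequence. Then $\sum\varepsilon_kx_k$ converges in measure if and only if, for every $\eta>0$, there is a projection $e\in\mathcal B$ with*
$$\tau(1-e)<\eta\quad\text{and}\quad\sum_k\tau\big(\min(|ex_ke|^2,1)\big)<\infty .$$

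The last theorem extends the factorization theorem of Nikishin [N] and Maurey [M].

**Theorem D (factorization).** *Let $\tau(1)=1$, let $Y$ be a Banach space of type $2$, and let $T:Y\to L_0(\mathcal M)$ be linear and continuous in measure. For every $\eta>0$ there are a projection $e\in\mathcal M$ with $\tau(1-e)<\eta$ and a constant $L$ such that*
$$\|eT(x)e\|_2\le L\|x\|\qquad(x\in Y).$$

Along the way we answer Problem 7.1 of [JSXZ] affirmatively (Remark 4.3).

### Method

The papers [C, CR] use additive decompositions such as $a_k=u_k\alpha+\beta u_k$. We instead multiply the summands on both sides by a contraction $W^{1/2}$. This can only decrease the singular values of the sum. We choose $W$ so that the rescaled sum satisfies a Paley–Zygmund inequality.

The simplest such choice, (2.2) below, is the equation for the Cauchy transform of an operator-valued semicircular element. It was solved by a contraction argument in [HRS]. It is a regularized form of Gurvits' operator scaling [G]; see also [MS].

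## 2. Tools

We use the following standard facts [FK]. For $\lambda,\lambda'\ge0$ and contractions $a,b$,
$$d(\lambda+\lambda';x+y)\le d(\lambda;x)+d(\lambda';y),\qquad d(\lambda;axb)\le d(\lambda;x)=d(\lambda;x^*).$$
Also $d(\lambda;x)\le d(\lambda;y)$ when $0\le x\le y$. For projections $e,f$ we have $\tau(1-e\wedge f)\le\tau(1-e)+\tau(1-f)$ and $\operatorname{rk}(x-exe)\le2\tau(1-e)$. In particular, a truncation of cost $\gamma$ satisfies
$$\operatorname{rk}\sum_k\pm(x_k-y_k)\le2\gamma\quad\text{for every choice of signs}.\tag{2.1}$$

### Scaling

Let $\mathcal W$ be the set of invertible $W\in\mathcal B$ with $0\le W\le1$.

**Lemma 2.1.** *Let $H:\mathcal W\to\mathcal B$ satisfy $0\le H(W)\le A$ for a constant $A$. Suppose that $r^{-1}W\le W'\le rW$ implies $H(W')\le rH(W)$. Put $F(W)=(1+H(W))^{-1}$. Then the iterates $F^m(1)$ converge in norm, at a rate depending only on $A$, to some $W\in\mathcal W$ with*
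$$W+W^{1/2}H(W)W^{1/2}=1.$$

*Proof.* The map $F$ preserves the set $\{(1+A)^{-1}\le W\le1\}$. On this set let $\delta(W,W')$ be the least $\delta\ge0$ with $W'\le(1+\delta)W$ and $W\le(1+\delta)W'$. Then
$$\|W-W'\|\le\delta(W,W')\le(1+A)\|W-W'\|.$$
Put $\theta=A/(1+A)$, so that $H(W)\le\theta(1+H(W))$. With $\delta=\delta(W,W')$,
$$1+H(W')\le1+(1+\delta)H(W)\le(1+\theta\delta)(1+H(W)).$$
By symmetry, $\delta(F(W),F(W'))\le\theta\,\delta(W,W')$. So $F$ is continuous and $\|F^{m+1}(1)-F^m(1)\|\le A\theta^m$. The limit satisfies $W^{-1}=1+H(W)$. ∎

Put $\varphi(t)=t^2/(1+t^2)$ and $\psi(t)=t/(1+t)$. We apply the lemma to three maps. In each case the hypotheses hold because conjugation and $\mathcal E$ preserve order, while inversion reverses it.

For bounded self-adjoint $a_k$, take $\mathcal B=\mathcal M$ and $H(W)=\sum a_kWa_k$. We get
$$W+\sum_k(W^{1/2}a_kW^{1/2})^2=1.\tag{2.2}$$
For bounded self-adjoint $x_k$, take $H(W)=\sum\mathcal E\big(x_k(W^{-1}+x_kWx_k)^{-1}x_k\big)$. We get
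$$W+\sum_k\mathcal E\varphi(W^{1/2}x_kW^{1/2})=1.\tag{2.3}$$
For bounded $x_k\ge0$ and $\kappa>0$, take $H(W)=\kappa\sum\mathcal E\big(x_k^{1/2}(1+x_k^{1/2}Wx_k^{1/2})^{-1}x_k^{1/2}\big)$. We get
$$W+\kappa\sum_k\mathcal E\psi(W^{1/2}x_kW^{1/2})=1.\tag{2.4}$$

For $0\le W\le1$, write $e_W=\chi_{[1/2,1]}(W)$ and $c_W=e_WW^{-1/2}$, defined by functional calculus. Then
$$\|c_W\|^2\le2,\qquad e_Wxe_W=c_W(W^{1/2}xW^{1/2})c_W .\tag{2.5}$$
A *test projection* is a projection $h\in\mathcal B$ of finite trace with $h\le1-e_W$. It satisfies $h(1-W)h\ge h/2$. The supremum of the traces of test projections is $\tau(1-e_W)$.

### Moment estimates

**Lemma 2.2 (Paley–Zygmund).** *Let $P\ge0$ and $t<\infty$. If $\operatorname{rk}P\le t$, $\tau(P)\ge\alpha t$ and $\tau(P^2)\le\beta t$, then $d(\alpha/2;P)\ge\alpha^2t/(4\beta)$.*

*Proof.* Split $P$ at the level $\alpha/2$. By Cauchy–Schwarz, $\alpha t\le\alpha t/2+(\beta t)^{1/2}d(\alpha/2;P)^{1/2}$. ∎

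For $v_k\in\mathcal M\cap L_2$ we have
$$\mathbb E\Big\|\sum\varepsilon_kv_k\Big\|_4^4\le\Big\|\sum v_k^*v_k\Big\|_2^2+2\Big\|\sum v_kv_k^*\Big\|_2^2.\tag{2.6}$$
To see this, expand the left side into the three pairings. The crossing pairing is bounded using $|\tau((v_j^*v_k)^2)|\le\|v_j^*v_k\|_2^2=\tau(v_jv_j^*v_kv_k^*)$.

Next, suppose the $\mathcal M_k$ are pairwise independent. Let $z_k\in\mathcal M_k$ satisfy $0\le z_k\le1$, $\sum\mathcal Ez_k\le2$ and $t=\sum\tau(z_k)<\infty$. The elements $z_k-\mathcal Ez_k$ are orthogonal to each other and to $L_2(\mathcal B)$. Hence
$$\Big\|\sum(z_k-\mathcal Ez_k)\Big\|_2^2\le t,\qquad\Big\|\sum z_k\Big\|_2^2\le3t.\tag{2.7}$$

### Reduction to bounded self-adjoint summands

It suffices to prove the lower bounds for $d$ in Theorems A–C for bounded self-adjoint summands, at the price of a factor $4$.

First, replacing $x_k$ by $x_k\chi_{[0,R]}(|x_k|)$ changes all costs, and the distribution function of the sum, by at most $\sum d(R;x_k)$. This tends to $0$ as $R\to\infty$. For Theorem A, instead put $f=\bigwedge_k\chi_{[0,R]}(|a_k|)$, replace $a_k$ by $fa_kf$, and intersect the resulting projection with $f$.

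Second, replace $x_k$ by $\begin{pmatrix}0&x_k\\x_k^*&0\end{pmatrix}\in M_2(\mathcal M_k)$, with the trace $\operatorname{Tr}\otimes\tau$. This doubles the distribution function of the sum. It preserves pairwise independence and freeness, now over $M_2(\mathcal B)$.

Given a truncation $(\hat e,\hat y)$ of the new sequence, let $1-e$ be the join of the supports of the two diagonal entries of $1-\hat e$. Then $e\oplus e\le\hat e$ and $\tau(1-e)\le2(\operatorname{Tr}\otimes\tau)(1-\hat e)$. Let $y_k$ be the $(1,2)$ entry of $\hat y_k$. The constraints defining $N$ and $\widetilde N$ pass from $\hat y$ to $y$, and the cost at most doubles. The same choice of $e$ works for $K_a$.

## 3. Proof of Theorem A

**Proposition 3.1.** *Let $a_k\in\mathcal M$ be self-adjoint and let $W$ solve (2.2). Then*
$$\sum_k(e_Wa_ke_W)^2\le2,\qquad\tau(1-e_W)\le48\,d\Big(\tfrac12;\sum\varepsilon_ka_k\Big).$$

*Proof.* Since $e_W\le2W$,
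$$\sum(e_Wa_ke_W)^2\le2e_W\Big(\sum a_kWa_k\Big)e_W=2e_W(W^{-1}-1)e_W\le2.$$

Put $u_k=W^{1/2}a_kW^{1/2}$, so that $\sum u_k^2=1-W$. For a test projection $h$ let $Z=\sum\varepsilon_ku_kh$. Then $\operatorname{rk}Z\le\tau(h)$ and
$$\|Z\|_2^2=\tau(h(1-W)h)\ge\tau(h)/2.$$
Both $\sum hu_k^2h$ and $\sum u_khu_k$ are positive contractions of trace at most $\tau(h)$. So (2.6) gives $\|Z\|_4^4\le3\tau(h)$. Lemma 2.2, applied to $Z^*Z$, yields $d(\frac12;Z)\ge\tau(h)/48$.

Finally $Z=W^{1/2}(\sum\varepsilon_ka_k)W^{1/2}h$, so $d(\frac12;Z)\le d(\frac12;\sum\varepsilon_ka_k)$. Take the supremum over $h$. ∎

By homogeneity, $K_a(2\sqrt2\lambda)\le48\,d(\lambda;\sum\varepsilon_ka_k)$ for bounded self-adjoint $a_k$. The reduction in Section 2 gives Theorem A. ∎

The proof uses only orthonormality and (2.6). It therefore applies equally to Gaussian and free semicircular variables in place of the signs.

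## 4. Lower bounds for independent sums

Theorem A produces a projection in $\mathcal M$, whereas Theorem B needs one in $\mathcal B$. The next lemma bridges this gap.

**Lemma 4.1.** *Let $y\in L_0(\mathcal M)$ be self-adjoint and put $p=\chi_{(1,\infty)}(|y|)$. Let $q=1-e$ be a projection of finite trace, and suppose $d(\frac12;eye)<\infty$. Then $\tau(p)<\infty$ and*
$$\tau(p)\le18\,\tau(pq)+d(\tfrac12;eye).$$

*Proof.* Finiteness follows from $\operatorname{rk}(y-eye)\le2\tau(q)$. Replacing $y$ by $y\chi_{[0,R]}(|y|)$ and letting $R\to\infty$, we may assume $y$ is bounded.

Let $g=p\chi_{[0,1/9]}(pqp)$ and $r=\chi_{(1/2,\infty)}(|eye|)$. Then $\tau(p-g)\le9\tau(pq)$, and every vector $w$ in the range of $g$ satisfies
$$\|qw\|\le\tfrac13\|w\|,\qquad\|ew\|^2\ge\tfrac89\|w\|^2 .$$
It suffices to prove $\tau(g)\le\tau(p-g)+\tau(r)$.

Suppose this fails. The right support of $(p-g)ye$ has trace at most $\tau(p-g)$. Hence there is a unit vector $v$ in the range of $g$ with $(p-g)yev=0$ and $rv=0$.

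Put $\xi=ev$. The vector $w=py\xi$ lies in the range of $g$, and
$$\|w\|\ge\|p\xi\|\ge\langle\xi,v\rangle\ge\tfrac89.$$
Moreover,
$$\|(1-p)y\xi\|\le\|(1-p)\xi\|=\|(1-p)qv\|\le\tfrac13.$$
Therefore $\|eyev\|\ge\|ew\|-\frac13\ge(\frac89)^{3/2}-\frac13>\frac12$. This contradicts $rv=0$. ∎

For the rest of this section the $\mathcal M_k$ are pairwise independent.

**Lemma 4.2.** *Let $y_k\in L_0(\mathcal M_k)$ be self-adjoint and put $p_k=\chi_{(1,\infty)}(|y_k|)$. Suppose $\sum\mathcal Ep_k\le2$. If a projection $e\in\mathcal M$ satisfies $\|ey_ke\|\le\frac12$ for all $k$, then*
$$\sum\tau(p_k)\le400\,\tau(1-e).$$

*Proof.* Put $q=1-e$ and $t=\sum\tau(p_k)$. We may assume $\tau(q)<\infty$. By Lemma 4.1, $t$ is finite. The same lemma and (2.7) give
$$t\le18\,\tau\Big(q\sum p_k\Big)\le36\,\tau(q)+18\sqrt{\tau(q)\,t}\le198\,\tau(q)+t/2.\qquad∎$$

**Remark 4.3.** Let $\mathcal B=\mathbb C$, $\tau(1)=1$, $0\le x_k\le a$ and $\sum\operatorname{rk}x_k\le1$. Apply Lemma 4.2 with $y_k=x_k/(2\lambda)$ and $e=\chi_{[0,\lambda]}(a)$. It gives $\sum d(2\lambda;x_k)\le400\,d(\lambda;a)$. Hence $\mu(400t;\bigoplus x_k)\le2\mu(t;a)$ for all $t>0$. This answers [JSXZ, Problem 7.1].

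**Proposition 4.4.** *Let $x_k\in\mathcal M_k$ be self-adjoint, let $W$ solve (2.3), and put $y_k=W^{1/2}x_kW^{1/2}$. Then*
$$N_x(3)\le\tau(1-e_W)+\sum_kd(1;y_k)\le C\,d\Big(\tfrac16;\sum\varepsilon_kx_k\Big).$$

*Proof.* Put $p_k=\chi_{(1,\infty)}(|y_k|)$, $s_k=y_k(1-p_k)$ and $t=\sum\tau(p_k)$. Since $\varphi(y_k)\le p_k+s_k^2\le2\varphi(y_k)$, equation (2.3) gives
$$1-W\le\sum\mathcal E(p_k+s_k^2)\le2.\tag{4.1}$$
By (2.5) and (4.1), $\|(c_Ws_kc_W)\|_\cap\le\sqrt8$. The truncation $(e_W,(c_Ws_kc_W))$ has cost at most $\tau(1-e_W)+t$. This proves the first inequality.

Let $\sigma=d(\frac16;\sum\varepsilon_kx_k)$, which we may assume finite. Then $d(\frac16;\sum\varepsilon_ky_k)\le\sigma$. Proposition 3.1, applied in $\mathcal M$ to the operators $3y_k$, gives a projection $e\in\mathcal M$ with $\tau(1-e)\le48\sigma$ and $\|ey_ke\|\le\sqrt2/3<\frac12$. By (4.1) and Lemma 4.2,
$$t\le C\sigma .$$

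It remains to bound $\tau(h)$ for a test projection $h$ of our solution $W$ of (2.3). We may assume $\tau(h)>4t$. Put $Z=\sum\varepsilon_ks_kh$. Then $\operatorname{rk}Z\le\tau(h)$, and by (4.1),
$$\|Z\|_2^2\ge\tau(h(1-W)h)-t\ge\tau(h)/4.$$
Estimate (2.7) applies to both sequences $(hs_k^2h)$ and $(s_khs_k)$. Each has total trace at most $2\tau(h)$. So (2.6) gives $\|Z\|_4^4\le18\tau(h)$. By Lemma 2.2,
$$\frac{\tau(h)}{1152}\le d(8^{-1/2};Z)\le d\Big(\tfrac16;\sum\varepsilon_ks_k\Big)\le\sigma+t\le C\sigma.\qquad∎$$

Homogeneity and the reduction in Section 2 now prove (B1).

**The positive case of (B1).** Let the $x_k\ge0$ be bounded and let $W$ solve (2.4) with $\kappa=1$. Define $y_k,p_k,s_k,t$ as above. Put $z_k=p_k+s_k=\min(y_k,1)$. Since $\psi(y_k)\le z_k\le2\psi(y_k)$,
$$1-W\le\sum\mathcal Ez_k\le2 .$$
The truncation $(e_W,(c_Ws_kc_W))$ shows that $N_x^+(4)\le\tau(1-e_W)+t$.

Let $\sigma=d(\frac14;\sum x_k)$, assumed finite. Then $d(\frac14;\sum y_k)\le\sigma$, and in particular $t<\infty$. We use Lemma 2.2 twice, with second moments bounded by (2.7).

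* Take $P=\sum p_k\le\sum y_k$, with $\alpha=1$ and $\beta=3$. This gives $t\le12\sigma$.
* For a test projection $h$, take $P=\sum hz_kh\le h(\sum y_k)h$, with $\alpha=\frac12$ and $\beta=6$. This gives $\tau(h)\le96\sigma$.

By homogeneity, $N_x^+(16\lambda)\le108\,d(\lambda;\sum x_k)$. ∎

## 5. Free sums: proof of Theorem C

We use two known results.

**Voiculescu's inequality** ([V1]; with amalgamation, [J]). If the $\mathcal M_k$ are free over $\mathcal B$ and $y_k\in\mathcal M_k$ satisfy $\mathcal Ey_k=0$, then $\|\sum y_k\|\le3\|y\|_\cap$.

**Subordination** [V2]. Let $y,y'$ be bounded self-adjoint elements of a tracial von Neumann algebra, free over $\mathcal B$, and let $\operatorname{Im}\zeta>0$. Then the conditional expectation of $(\zeta-y-y')^{-1}$ onto $W^*(\mathcal B,y)$ equals $(\omega-y)^{-1}$ for some $\omega\in\mathcal B$.

### Upper bounds

If $(e,y)$ is admissible for $\widetilde N_x(\lambda)$, then $\|\sum y_k\|\le4\lambda$. By (2.1), $d(4\lambda;S)\le2\widetilde N_x(\lambda)$. The positive case follows because $\widetilde N_x\le N_x^+$.

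In the symmetric case, let $\pi_k$ be the automorphisms and let $(e,y)$ be admissible for $N_x(\lambda)$. Replace $y_k$ by $(y_k-\pi_k(y_k))/2$. The new elements are centered, $\|y\|_\cap$ does not increase, and each rank in the cost at most doubles. Since $\operatorname{rk}(z-eze)\le2\tau(1-e)$ for every $z$, we get $d(3\lambda;S)\le2N_x(\lambda)$.

### Lower bounds

For positive summands the lower bound is part of (B1). For symmetric summands all the sums $\sum\pm x_k$ have the same distribution, so (B1) applies again.

In the general case we may assume that the $x_k$ are bounded and self-adjoint. Put $\sigma=d(\frac1{12};S)$. By homogeneity it suffices to prove $\widetilde N_x(50)\le C\sigma$.

*Step 1: symmetrization.* Work in $\mathcal M*_{\mathcal B}\mathcal M$, and let $x_k'\in\mathcal M_k'$ be the copy of $x_k$ in the second factor. The algebras $\mathcal M_k\vee\mathcal M_k'$ are free over $\mathcal B$. Exchanging any $x_k$ with $x_k'$ preserves the joint distribution. Hence
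$$d\Big(\tfrac16;\sum\varepsilon_k(x_k-x_k')\Big)\le2\sigma.$$
Apply Proposition 4.4 to the sequence $(x_k-x_k')$. We obtain $W\in\mathcal W$ such that $\delta_k=W^{1/2}(x_k-x_k')W^{1/2}$ satisfies
$$\sum\mathcal E\varphi(\delta_k)\le1,\qquad\tau(1-e_W)+\sum d(1;\delta_k)\le C\sigma.\tag{5.1}$$

*Step 2: removing the copies.* Put $a_k=W^{1/2}x_kW^{1/2}$ and
$$g_k=4i(4i-\delta_k)^{-1}-1 .$$
Let $u_k$ be the conditional expectation of $g_k$ onto $W^*(\mathcal B,a_k)\subset\mathcal M_k$. By subordination, $1+u_k$ is invertible and
$$a_k=\omega_k-4i(1+u_k)^{-1}\quad\text{for some }\omega_k\in\mathcal B.\tag{5.2}$$

The operator $g_k$ is normal, and $|g_k|^2=\delta_k^2(16+\delta_k^2)^{-1}\le\varphi(\delta_k)$. The Kadison–Schwarz inequality and (5.1) give
$$\sum\mathcal E(u_k^*u_k)\le1,\qquad\sum\mathcal E(u_ku_k^*)\le1.$$
Split $g_k$ according to whether $|\delta_k|\le1$. The first part has norm at most $\frac14$. The second has squared $L_2$-norm at most $d(1;\delta_k)$. Conditional expectations contract both norms, so
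$$d(\tfrac12;u_k)\le16\,d(1;\delta_k).$$

Put $u_k^\circ=u_k\chi_{[0,1/2]}(|u_k|)$ and
$$v_k=(1+u_k^\circ)^{-1}-1=-(1+u_k^\circ)^{-1}u_k^\circ=-u_k^\circ(1+u_k^\circ)^{-1}.$$
Then $\|v_k\|\le1$, $v_k^*v_k\le4u_k^*u_k$ and $v_kv_k^*\le4u_ku_k^*$. Define
$$z_k=-4i(v_k-\mathcal Ev_k),\qquad b_k=\omega_k-4i(1+\mathcal Ev_k)\in\mathcal B .$$
We have $\mathcal Ez_k=0$ and $\|z\|_\cap\le8$. By (5.2),
$$a_k-b_k-z_k=-4i\big((1+u_k)^{-1}-(1+u_k^\circ)^{-1}\big).$$
By the resolvent identity, this has rank at most $\operatorname{rk}(u_k-u_k^\circ)=d(\frac12;u_k)$. Hence
$$\sum\operatorname{rk}(a_k-b_k-z_k)\le C\sigma.\tag{5.3}$$

*Step 3: the mean.* Put $b=\sum b_k$. We have $d(1;\sum a_k)\le\sigma$, and $\|\sum z_k\|\le24$ by Voiculescu's inequality. So (5.3) gives $d(25;b)\le C\sigma$, and hence $d(50;c_Wbc_W)\le C\sigma$. Put
$$e=e_W\wedge\chi_{[0,50]}(|c_Wbc_W|),\qquad y_k=ec_W(b_k+z_k)c_We .$$
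Then $\|\sum\mathcal Ey_k\|\le50$ and $\|(y_k-\mathcal Ey_k)\|_\cap\le16$. By (2.5), (5.1) and (5.3), the cost of $(e,y)$ is at most $C\sigma$. ∎

## 6. The upper bound (B2) and the corollaries

We telescope over scales, a standard device (compare [JOWZ]). Let $(e,y)$ and $(e',y')$ be truncations of $x$ with $\|y\|_\cap,\|y'\|_\cap\le\lambda$, and let $c$ be the sum of their costs. Put $w=y-y'$ and $f=e\wedge e'$. Then
$$\|w\|_\cap\le2\lambda,\qquad\tau(1-f)+\sum\operatorname{rk}(fw_kf)\le c.\tag{6.1}$$
The three terms of the decomposition
$$w_k=fw_kf+w_k(1-f)+(1-f)w_kf\tag{6.2}$$
are orthogonal in $L_2$. Since $f\in\mathcal B$, (6.1) gives $\sum\|w_k\|_2^2\le8\lambda^2c$.

**Proof of (B2).** The Burkholder–Rosenthal inequality of Junge and Xu [JX] states that, for independent centered $w_k$ and $2\le r<\infty$,
$$\Big\|\sum w_k\Big\|_r\le C_r\max\Big\{\Big(\sum\|w_k\|_r^r\Big)^{1/r},\Big\|\sum\mathcal E(w_k^*w_k)\Big\|_{r/2}^{1/2},\Big\|\sum\mathcal E(w_kw_k^*)\Big\|_{r/2}^{1/2}\Big\}.$$
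The semifinite case follows from the finite case by compressing with finite trace projections of $\mathcal B$. The inequality applies to $(\varepsilon_kw_k)$ for arbitrary $w_k\in\mathcal M_k\cap L_2$. Its right side is at most $C_r\|w\|_\cap^{1-2/r}(\sum\|w_k\|_2^2)^{1/r}$. For $w$ as in (6.1), this is at most $C_r\lambda c^{1/r}$.

We may assume that the right side of (B2) is finite. Put $\lambda_j=2^{-j}\lambda$ and $r=2p$. For $j\ge0$, choose a truncation $(e_j,y^j)$ of cost $\gamma_j<\infty$ with $\|y^j\|_\cap\le\lambda_j$. Then $y_k^0=\sum_j(y_k^j-y_k^{j+1})$ in operator norm. Hence
$$\Big\|\sum_k\varepsilon_ky_k^0\Big\|_r\le C_r\sum_j\lambda_j(\gamma_j+\gamma_{j+1})^{1/r}.$$
By (2.1) and the inequalities of Chebyshev and Hölder,
$$d(\lambda;X)\le2\gamma_0+\lambda^{-r}\Big\|\sum_k\varepsilon_ky_k^0\Big\|_r^r\le C_p\sum_j2^{-jp}\gamma_j.$$
Taking the infimum over the truncations proves (B2).

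For positive summands, use truncations admissible for $N_x^+(\lambda_j)$. They also satisfy $\|y^j\|_\cap\le\lambda_j$. With $w=y^j-y^{j+1}$ and $c=\gamma_j+\gamma_{j+1}$, the sum $\sum(w_k-\mathcal Ew_k)$ is estimated as above. The mean $b=\sum\mathcal Ew_k$ satisfies
$$\|b\|\le\lambda_j,\qquad\operatorname{rk}(b-fbf)\le2c,\qquad\|fbf\|_1\le\sum\|fw_kf\|_1\le\lambda_jc.$$
Hence $\|b\|_r\le C\lambda_jc^{1/r}$, and the rest of the proof is unchanged. This completes the proof of Theorem B. ∎

**Proof of Corollary 1.** We have $\tau\Phi(|z|)=\int_0^\infty d(\lambda;z)\,d\Phi(\lambda)$. For $a>0$ we also have $\int_0^\infty N_x(\lambda/a)\,d\Phi(\lambda)=\int_0^\infty\Phi(aD_x(t))\,dt$, and likewise for $N^+_x$ and $\widetilde N_x$. Integrate Theorems B and C against $d\Phi$, choosing $p$ in (B2) with $2^p>\kappa$. ∎

**Proof of Corollary 2.** The first inequality follows from the $p$-triangle inequality and the Jensen inequality $\tau(A^{p/2})\le\tau((\mathcal EA)^{p/2})$ for $A\ge0$. Here the conditional expectation also averages the signs.

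For the second inequality, note first that $R_p$ is subadditive. Indeed, for sequences $c^1,\dots,c^m$, the matrix $G=\big(\sum_k\mathcal E(c_k^{i*}c_k^j)\big)_{ij}$ is positive. The columns $G_j$ of $G^{1/2}$ satisfy
$$|G_j|^2=\sum_k\mathcal E|c_k^j|^2,\qquad\Big|\sum_jG_j\Big|^2=\sum_k\mathcal E\Big|\sum_jc_k^j\Big|^2.$$
So the column term is subadditive by the $p$-triangle inequality. The row term is treated in the same way.

Put $\lambda_j=2^{j/p}$ and take $J\ge1$ with $\lambda_J\ge\|x\|_\cap$. For $|j|\le J$, choose truncations $(e_j,y^j)$ with $\|y^j\|_\cap\le\lambda_j$ and cost $\gamma_j$, as follows:

* for $j=J$, take $(1,x)$, which has cost $0$;
* for $j=-J$, take $(1,0)$, which has cost $\sum\operatorname{rk}x_k$;
* otherwise, take $\gamma_j$ arbitrarily close to $N_x(\lambda_j)$.

By (6.1) and (6.2), $R_p(y^j-y^{j-1})\le2(2\lambda_j)^p(\gamma_j+\gamma_{j-1})$. Summing over $j$ and letting $J\to\infty$, we get
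$$R_p(x)\le C\sum_{j\in\mathbb Z}2^jN_x(2^{j/p})\le C\int_0^\infty N_x(\lambda)\,d(\lambda^p).$$
By (B1), the last expression is at most $C\,\mathbb E\|\sum\varepsilon_kx_k\|_p^p$. ∎

Write $m(z)=\tau(\min(|z|^2,1))=\int_0^1d(\lambda;z)\,2\lambda\,d\lambda$. Then
$$m(z)\le\|z\|_2^2,\qquad m(z)\le m(z')+\operatorname{rk}(z-z').\tag{6.3}$$

**Proof of Corollary 3.** Suppose the series converges in measure, and fix $\delta>0$. Divide all but finitely many indices into consecutive finite blocks $I_j$, $j\ge1$, with
$$d\Big(2^{-j};\sum_{k\in I_j}\varepsilon_kx_k\Big)\le\delta2^{-j}.$$
By (B1), each block has a truncation $(e_j,(y_k)_{k\in I_j})$ with $\|(y_k)_{k\in I_j}\|_\cap\le18\cdot2^{-j}$ and cost at most $C\delta2^{-j}$. Put $e=\bigwedge e_j$. Then $\tau(1-e)\le C\delta$. By (6.3), the sum of $m(ex_ke)$ over $I_j$ is at most $18^24^{-j}+C\delta2^{-j}$, which is summable in $j$.

Conversely, given $\eta$ and $e$, split each $ex_ke$ at the level $1$ of its modulus. The large parts have summable ranks, and the small parts have summable squared $L_2$-norms. By orthogonality and Chebyshev's inequality, for every $\lambda>0$,
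$$\limsup_{n,n'\to\infty}d\Big(\lambda;\sum_{k=n}^{n'}\varepsilon_kx_k\Big)\le2\eta.$$
Since $\eta$ is arbitrary, the series is Cauchy in measure. ∎

## 7. Factorization: proof of Theorem D

The classical proof uses a convexity argument, which is unavailable because $W\mapsto\tau(WaWa)$ need not be convex. We first find a projection in an ultrapower of $\mathcal M$. The following lemma then brings it back to $\mathcal M$.

**Lemma 7.1.** *Let $\mathcal M\subset\mathcal N$ be a unital inclusion of von Neumann algebras, let $\tau$ be a faithful normal tracial state on $\mathcal N$, and let $e\in\mathcal N$ be a projection. There is a projection $f\in\mathcal M$ with $\tau(1-f)\le72\,\tau(1-e)$ such that*
$$d(4\lambda;faf)\le2\,d(\lambda;eae)$$
*for all $\lambda>0$ and all self-adjoint $a\in L_0(\mathcal M)$.*

*Proof.* Put $q=1-e$ and let $\mathcal E:\mathcal N\to\mathcal M$ be the conditional expectation. Solve (2.4) over $\mathcal M$, with $\kappa=36$ and the single summand $Rq$:
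$$W_R+36\,\mathcal E\psi(RW_R^{1/2}qW_R^{1/2})=1.$$
Taking traces gives $\tau(1-W_R)\le36\,\tau(q)$.

Here $H(W)=36\,\mathcal E\big(q(R^{-1}+qWq)^{-1}q\big)$. So the map $F$ of Lemma 2.1 is increasing in $W$ and decreasing in $R$. It follows that $W_R$ decreases as $R\to\infty$. Let $W$ be its strong limit. Then $\tau(1-W)\le36\,\tau(q)$.

For $R\ge R_0$ we have $\mathcal E\psi(R_0W_R^{1/2}qW_R^{1/2})\le\frac1{36}$. Let $R\to\infty$ and then $R_0\to\infty$. We find that the left support $q'$ of $W^{1/2}q$ satisfies
$$\mathcal Eq'\le\tfrac1{36}.$$

Put $e'=1-q'$, so that $e'W^{1/2}=e'W^{1/2}e$. Put $y=W^{1/2}aW^{1/2}/(2\lambda)$ and $p=\chi_{(1,\infty)}(|y|)\in\mathcal M$. Then $d(\frac12;e'ye')\le d(\lambda;eae)$. Lemma 4.1 gives
$$\tau(p)\le18\,\tau(p\,\mathcal Eq')+d(\lambda;eae)\le\tfrac12\tau(p)+d(\lambda;eae).$$
Take $f=e_W$. Then $\tau(1-f)\le2\tau(1-W)$, and (2.5) gives $d(4\lambda;faf)\le\tau(p)$. ∎

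**Proof of Theorem D.** Regard $Y$ as a real space. By treating the real and imaginary parts of $T$ separately and intersecting the two projections, we may assume that $T$ takes self-adjoint values.

Fix $\delta>0$. By type $2$, the random vectors $\sum\varepsilon_ix_i$ with $\sum\|x_i\|^2\le1$ are uniformly bounded in probability. By continuity, $T$ maps bounded sets to sets bounded in measure. After multiplying $T$ by a positive constant, we may therefore assume
$$d\Big(\tfrac12;\sum\varepsilon_iT(x_i)\Big)\le\delta\quad\text{whenever}\quad\sum\|x_i\|^2\le1.\tag{7.1}$$

*Step 1: finitely many vectors.* Let $I=\{x_1,\dots,x_n\}$ be a set of unit vectors. Choose a projection $g$ with $\tau(1-g)\le\delta$ such that all $a_i=gT(x_i)g$ are bounded.

For a probability vector $\theta$, let $W_\theta$ be the solution of (2.2) given by Lemma 2.1 for the coefficients $\sqrt{\theta_i}\,a_i$. It is norm continuous in $\theta$, being a uniform limit of continuous iterates. By Proposition 3.1 and (7.1), $\tau(1-e_{W_\theta})\le48\delta$. The functions $\beta_i(\theta)=\|W_\theta^{1/2}a_iW_\theta^{1/2}\|_2^2$ are continuous, and
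$$\sum_i\theta_i\beta_i(\theta)=\tau(1-W_\theta)\le1.\tag{7.2}$$

By Brouwer's theorem, the self-map of the simplex
$$\theta_i\longmapsto\frac{\theta_i+(\beta_i(\theta)-1)_+}{1+\sum_j(\beta_j(\theta)-1)_+}$$
has a fixed point. At this point $(\beta_i-1)_+=\theta_i\sum_j(\beta_j-1)_+$ for all $i$. If the last sum were positive, then $\beta_i>1$ whenever $\theta_i>0$, contradicting (7.2). So all $\beta_i\le1$.

For this $\theta$, put $e_I=g\wedge e_{W_\theta}$. By (2.5),
$$\tau(1-e_I)\le49\delta,\qquad\|e_IT(x)e_I\|_2\le2\quad(x\in I).$$

*Step 2: all vectors.* Take an ultrafilter $\mathcal U$ on the nonempty finite subsets of the unit sphere of $Y$ that contains $\{I:x\in I\}$ for every unit vector $x$. Let $\mathcal N$ be the tracial ultrapower $\mathcal M^{\mathcal U}$ and put $e=(e_I)\in\mathcal N$. Then $\tau(1-e)\le49\delta$.

Fix a unit vector $x$, and put $a=T(x)$ and $a_R=a\chi_{[0,R]}(|a|)$. For $\rho>0$, (6.3) gives
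$$m(\rho\,eae)\le\lim_{\mathcal U}m(\rho\,e_Ia_Re_I)+d(R;a)\le4\rho^2+2\,d(R;a).$$
Let $R\to\infty$, divide by $\rho^2$, and let $\rho\to0$. We obtain $\|eae\|_2\le2$.

Lemma 7.1 now provides a projection $f\in\mathcal M$ with $\tau(1-f)\le72\cdot49\,\delta$ and $\|fT(x)f\|_2^2\le128$ for every unit vector $x$. Taking $\delta$ small completes the proof. ∎
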